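# The distortion of a knot and the roots of its Alexander polynomial

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that if $e^h$ is a root of the Alexander polynomial of a knot, then the knot has Gromov distortion at least $(12|h|)^{-1/2}$. The exponent is optimal. It follows that the torus knot $T_{p,q}$ has distortion at least $\sqrt{pq}/9$. In particular, the distortion of $T_{2,q}$ tends to infinity, which settles a problem posed by Pardon in 2011. The bound is stable under connected sum and concordance.

## 1. Introduction

The *distortion* of a rectifiable simple closed curve $K\subset\mathbb R^3$ is
$$\delta(K)=\sup_{x\ne y\in K}\frac{d_K(x,y)}{|x-y|},$$
where $d_K$ is distance along $K$. For a tame knot type $\mathcal K$, let $\delta(\mathcal K)$ be the infimum over all rectifiable representatives. Gromov [Gr] asked whether distortion is bounded on all knot types, and in particular on torus knots.

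### Previous results

- Denne and Sullivan [DS] proved that every nontrivial tame knot has $\delta\ge5\pi/3$.
- Pardon [Pa] answered Gromov's question by bounding distortion below in terms of representativity. For torus knots he obtained $\delta(T_{p,q})\ge\min(p,q)/160$.
- Gromov and Guth [GG] gave lower bounds using branched covers. Blair, Campisi, Taylor and Tomova [BCTT] gave one in terms of the minimum of bridge number and bridge distance.
- The preprint [KD] gave lower bounds for $T_{p,p+1}\#\mathcal J$ that are uniform in $\mathcal J$.
- In the other direction, Studer [St] proved $\delta(T_{2,q})\le 7q/\log q$ for large $q$.

Pardon wrote that "surely $\lim_{p\to\infty}\delta(T_{2,p})=\infty$, though at present it seems that a significant new idea would be needed". The methods of [Pa] and [GG] estimate conformal length, which is bounded on this family, as is bridge number. To my knowledge, no lower bound for $\delta(T_{2,q})$ growing with $q$ was known.

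### New results

Write $\Delta_K$ for the Alexander polynomial, and put
$$\Theta(K)=\sup_{x\in\mathbb R^3,\ r>0}\frac{\operatorname{length}(K\cap B(x,r))}{r}.$$
The set $K\cap B(x,r)$ lies within arclength $2r\delta(K)$ of any one of its points, so $\Theta(K)\le4\delta(K)$.

**Theorem 1.** *Let $K$ be a tame rectifiable knot, and let $h\in\mathbb C$ satisfy $\Delta_K(e^h)=0$. Then*
$$|h|\,\Theta(K)\,\delta(K)>\tfrac13,\qquad\text{and hence}\qquad \delta(K)>\frac1{\sqrt{12|h|}}.$$

**Theorem 2.** *For all coprime $p,q\ge2$,*
$$\delta(T_{p,q})\ge\frac{\sqrt{pq}}9 .$$
*The same bound holds for $T_{p,q}\#\mathcal J$, for every tame knot $\mathcal J$, and for every knot concordant to $T_{p,q}$.*

Theorem 2 solves Pardon's problem and improves his bound for every torus knot. Since $\delta(T_{p,p+1})=O(p)$ [Pa], the exponent $1/2$ in Theorem 1 cannot be improved. Section 6 gives further applications to twist families, iterated torus knots and alternating knots.

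### Method

The strategy resembles one in the work of Lunel, de Mesmay and Spreer [LMS] on hard diagrams of split links. They single out a moving part of a link and remove its self-crossings, following Chambers and Liokumovich [CL], so that only its crossings with the rest are counted. They then show that a topological label cannot change while this count is small. Topology forces the label to change, so the count must become large.

Their label records whether two bubble tangles choose the same side of a sphere. It takes two values and requires high representativity, which $T_{2,q}$ lacks. Our argument has different ingredients, so no theorem of [LMS] is needed.

Our moving part is an arc of $K$. Our label is a continuous function $c:K\to\mathbb C$, an analytic form of an Alexander colouring. In the formula for the change of $c$ along an arc, the self-crossings of the arc cancel exactly. Only its interaction with the rest of $K$ remains, multiplied by $h$, and distortion bounds this interaction. If $|h|\Theta\delta$ is small, the label must therefore be constant, which contradicts $\Delta_K(e^h)=0$.

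The interpretation of Alexander roots is due to Burde [Bu] and de Rham [dR]. The use of Gauss integrals as averaged crossing counts is classical; see Freedman and He [FH].

## 2. Notation and integral estimates

Fix a tame rectifiable knot $K$ with $\delta=\delta(K)<\infty$. Write $\Theta=\Theta(K)$ and $X=\mathbb R^3\setminus K$. Integrals over $K$ are with respect to arclength, and $T$ is the unit tangent, defined almost everywhere. Vector fields may be complex, with $\cdot$ and $\times$ extended bilinearly. The letter $C$ denotes a finite constant, independent of the mollification parameter $\varepsilon$, whose value does not matter.

Let $k(x)=x/(4\pi|x|^3)$. For a finite vector measure $\omega$, define the Biot–Savart field
$$\mathcal B\omega(x)=\int d\omega(y)\times k(x-y).$$
If $\operatorname{div}\omega=0$, then $\operatorname{div}\mathcal B\omega=0$ and $\operatorname{curl}\mathcal B\omega=\omega$ as distributions. Moreover, $\mathcal B\omega$ is the only such field whose averages over unit balls tend to $0$ at infinity, because the difference of two such fields is harmonic.

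Let $J$ be the measure $T\,dz$ on $K$, and put $A=\mathcal BJ$. Then $\operatorname{div}A=0$ and $\operatorname{curl}A=J$. On $X$, the field $A$ is smooth and real, and its integral around a loop is the linking number of that loop with $K$. Put
$$P(x)=\int_K|k(x-z)|\,dz,\qquad Q(x)=\int_K\frac{dz}{|x-z|^{3/2}},\qquad R(x)=\int_K\frac{dz}{|x-z|}.$$
Then $|A|\le P$ and $Q(x)\ge C^{-1}(1+|x|)^{-3/2}$.

A subscript $\varepsilon$ denotes convolution with a standard radial mollifier supported in $B(0,\varepsilon)$. For $0<s<3$,
$$(|\cdot|^{-s})_\varepsilon(x)\le C\max(|x|,\varepsilon)^{-s}.\tag{1}$$
In particular,
$$P_\varepsilon\le CP,\qquad Q_\varepsilon\le CQ,\qquad \varepsilon^{1/2}P_\varepsilon\le CQ.\tag{2}$$
For every nonincreasing function $m\ge0$, the layer-cake formula gives
$$\int_K m(|z-x|)\,dz\le\Theta\int_0^\infty m(s)\,ds.\tag{3}$$
For example, $|z-z'|^{-1/2}$ is integrable on $K\times K$.

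**Lemma 3.** *For all $x\ne x'$ in $\mathbb R^3$ and $r>0$:*

(a) $\displaystyle\int_{B(x,r)}Q\le8\pi\Theta r^{5/2}$;

(b) $\displaystyle\int_{\mathbb R^3}|k(x-y)|\,|k(x'-y)|\,Q(y)\,dy\le7\Theta|x-x'|^{-3/2}$;

(c) $\displaystyle\int_{\mathbb R^3}|k(x-y)|\,P(y)Q(y)\,dy\le7\Theta\, Q(x)$;

(d) *$PQR$ and $PQ$ are integrable on $\mathbb R^3$.*

*Proof.* (a) Put $s=|z-x|$. The integral $\int_{B(x,r)}|y-z|^{-3/2}dy$ is always at most $\frac{8\pi}3r^{3/2}$. For $s>2r$ it is at most $\frac{4\pi}3r^3(s-r)^{-3/2}$. These bounds define a nonincreasing function of $s$ with integral $8\pi r^{5/2}$. Apply (3).

(b) By (a) and the layer-cake formula, every nonincreasing $m\ge0$ satisfies
$$\int m(|y-x|)Q(y)\,dy\le20\pi\Theta\int_0^\infty m(s)s^{3/2}\,ds.$$
Let $d=|x-x'|/2$. If $s$ is the smaller of $|y-x|$ and $|y-x'|$, the larger is at least $\max(s,d)$. Splitting space along the bisecting plane, we bound the integral in (b) by
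$$\frac{2\cdot20\pi\Theta}{16\pi^2}\int_0^\infty\frac{s^{-1/2}\,ds}{\max(s,d)^2}
=\frac{5\Theta}{2\pi}\cdot\frac83\,d^{-3/2}
=\frac{40\sqrt2}{3\pi}\,\Theta\,|x-x'|^{-3/2}.$$
The last constant is less than $7$.

(c) Integrate (b) over $x'\in K$.

(d) The argument for (b), with $m(s)=s^{-2}\max(s,d)^{-1}$, gives
$$\int |y-x|^{-2}|y-x'|^{-1}Q(y)\,dy\le C|x-x'|^{-1/2}.$$
Integrating over $x,x'\in K$ shows that $PQR$ is integrable. So is $PQ$, because $R$ has a positive lower bound on each bounded set and $PQ=O(|y|^{-7/2})$ at infinity. ∎

For a real function $\psi$ on $K$, define the seminorm
$$E(\psi)=\frac12\iint_{K\times K}\frac{|\psi(z)-\psi(z')|}{|z-z'|^{3/2}}\,dz\,dz'.$$
If $\psi$ is the indicator of an arc, only pairs with one point in the arc and one outside it contribute.

**Lemma 4.** *If $a\subset K$ is an arc of length $\ell$, then $E(\mathbf 1_a)\le9\Theta\sqrt{\delta\ell}$.*

*Proof.* Suppose $z\in a$ is at distance $u$ along $a$ from the nearer endpoint. Then $|z-z'|\ge u/\delta$ for all $z'\in K\setminus a$. By (3),
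$$\int_{K\setminus a}\frac{dz'}{|z-z'|^{3/2}}\le\Theta\int_0^\infty\max(s,u/\delta)^{-3/2}ds=3\Theta\sqrt{\delta/u}.$$
Hence $E(\mathbf 1_a)\le2\int_0^{\ell/2}3\Theta\sqrt{\delta/u}\,du=6\sqrt2\,\Theta\sqrt{\delta\ell}$. ∎

## 3. From a root to a label

Suppose that $\Delta_K(e^h)=0$. Since $\Delta_K(1)=\pm1$, we have $e^h\ne1$.

**Lemma 5.** *There is a smooth vector field $\alpha_0$, compactly supported in $X$, such that*
$$\operatorname{curl}\alpha_0+hA\times\alpha_0=0,\tag{4}$$
*and $\alpha_0$ is not of the form $\nabla u+huA$ with $u\in C^\infty(X)$.*

*Proof.* Identify vector fields with $1$-forms. As $A$ is closed on $X$, the operator $d_h=d+hA\wedge$ is a flat connection. It computes the cohomology of the rank-one local system $\mathcal L$ with meridional monodromy $e^{-h}$.

We use the classical fact [Bu, dR] that a rank-one local system on a knot complement, with meridional monodromy $t\ne1$, has nonzero first cohomology exactly when $\Delta_K(t)=0$. Removing the point at infinity does not affect this. The roots of $\Delta_K$ are invariant under inversion, so there is a $d_h$-closed $1$-form on $X$ that is not $d_h$-exact.

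By tameness, $K$ has a bounded open tubular neighbourhood $V$ with $V\setminus K$ homotopy equivalent to a torus. The local system is nontrivial on this torus, so $H^1(V\setminus K;\mathcal L)=0$. The exterior of a large ball is simply connected. Our form therefore equals $d_hu$ on the union of these two disjoint regions. Subtract $d_h(\chi u)$, where $\chi$ is a smooth cutoff that is supported in these regions and equals $1$ near $K$ and near infinity. ∎

For the rest of Sections 3 and 4, assume that
$$7|h|\Theta\le\tfrac12.\tag{5}$$
We now replace $\alpha_0$ by a divergence-free representative.

**Lemma 6.** *There is a function $\varphi:\mathbb R^3\to\mathbb C$ with $|\varphi(x)-\varphi(y)|\le C|x-y|^{1/2}$ and weak gradient satisfying $|\nabla\varphi|\le CQ$, for which the following holds. Put*
$$\alpha=\alpha_0+\nabla\varphi+h\varphi A,\qquad c=\varphi|_K,\qquad W=A\times\alpha .$$
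*Then $|W|\le C|A|Q$ almost everywhere, and $\omega=h(cJ-W)$ is a finite divergence-free measure with*
$$\operatorname{curl}\alpha=\omega,\qquad\alpha=\mathcal B\omega.\tag{6}$$

*Proof.* Consider the Banach space of measurable vector fields $F$ with finite norm $\operatorname{ess\,sup}|F|/Q$. By Lemma 3(c) and (5), the operator $F\mapsto h\,k*(A\cdot F)$ has norm at most $1/2$. The field $k*\operatorname{div}\alpha_0$ is bounded and is $O(|x|^{-2})$ at infinity, so it belongs to this space. Hence there is a solution $F$ of
$$F=k*f,\qquad f=-\operatorname{div}\alpha_0-hA\cdot F.$$

By Lemma 3(d), $f$ is integrable. Let $\varphi=-(4\pi|\cdot|)^{-1}*f$, so that $\nabla\varphi=F$ and $\operatorname{div}F=f$. Lemma 3(a) gives $\int_{B(x,r)}|\nabla\varphi|\le Cr^{5/2}$ for every ball. By Morrey's lemma [GT, Theorem 7.19], this implies that $\varphi$ has a representative satisfying the stated Hölder bound.

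The following product rules hold as distributions on $\mathbb R^3$:
$$\operatorname{div}(\varphi A)=A\cdot F,\qquad \operatorname{curl}(\varphi A)=F\times A+cJ.$$
Indeed, the corresponding rules hold for $\varphi_\varepsilon$. They pass to the limit because $\varphi_\varepsilon\to\varphi$ uniformly, $F_\varepsilon\to F$ almost everywhere, and $|A||F_\varepsilon|\le CPQ$ by (2).

The first rule gives $\operatorname{div}\alpha=0$. Since $A\times A=0$, we have $W=A\times(\alpha_0+F)$. Thus $|W|\le C|A|Q$, and $W$ is integrable. The second rule and (4) give
$$\operatorname{curl}\alpha=-hA\times\alpha_0-hA\times F+hcJ=\omega.$$
In particular $\operatorname{div}\omega=0$. Finally, $\alpha=O(|x|^{-3/2})$ at infinity, so $\alpha=\mathcal B\omega$ by uniqueness. ∎

The function $c$ is our label. Let $H$ and $N$ be the least nonnegative constants such that
$$|c(z)-c(z')|\le H|z-z'|^{1/2}\quad\text{on }K,\qquad |W|\le N|A|Q\quad\text{almost everywhere}.$$
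Both are finite by Lemma 6.

**Lemma 7.** $7\Theta N\le\sqrt2\,H/(4\pi)$.

*Proof.* Given $x\in X$, let $x^*$ be a nearest point of $K$. By (6), for almost every $x$,
$$\alpha(x)-hc(x^*)A(x)=h\int_K\big(c(z)-c(x^*)\big)\,T(z)\times k(x-z)\,dz-h\,\mathcal BW(x).$$
We have $|z-x^*|\le2|z-x|$ for $z\in K$. Together with Lemma 3(c), this bounds the right side by
$$|h|\Big(\frac{\sqrt2H}{4\pi}+7\Theta N\Big)Q(x).$$
The cross product of $A(x)$ with the left side is $W(x)$. Hence (5) gives
$$N\le |h|\frac{\sqrt2H}{4\pi}+\frac N2.$$
Solve for $N$, multiply by $7\Theta$, and use (5) again. ∎

## 4. Self-crossings cancel

Let
$$\Gamma(z,z')=\big(T(z)\times T(z')\big)\cdot k(z-z')$$
be the Gauss kernel. It is the density of signed crossings, averaged over projection directions. For a real function $\psi$, put $A^\psi=\mathcal B(\psi J)$. On $K$, we write $d\psi$ for the derivative of $\psi$ along $K$ times arclength.

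**Proposition 8.** *For every real $\psi\in C_c^\infty(\mathbb R^3)$,*
$$\int_Kc\,d\psi=\frac h2\iint_{K\times K}\big(c(z)-c(z')\big)\big(\psi(z)-\psi(z')\big)\Gamma(z,z')\,dz\,dz'+h\int_{\mathbb R^3}W\cdot A^\psi .\tag{7}$$

*Proof.* The smooth fields $A_\varepsilon=\mathcal BJ_\varepsilon$ and $\alpha_\varepsilon=\mathcal B\omega_\varepsilon$ satisfy
$$\operatorname{div}(A_\varepsilon\times\alpha_\varepsilon)=\alpha_\varepsilon\cdot J_\varepsilon-A_\varepsilon\cdot\omega_\varepsilon.$$
Multiply by $\psi$, integrate, and insert the two Biot–Savart formulas. Fubini's theorem applies because $J_\varepsilon$ is bounded with compact support and $\omega_\varepsilon$ is integrable. With
$$\kappa(x,y)=\big(\psi(x)-\psi(y)\big)k(x-y),$$
we obtain
$$-\int\nabla\psi\cdot(A_\varepsilon\times\alpha_\varepsilon)=\iint\big(J_\varepsilon(x)\times\omega_\varepsilon(y)\big)\cdot\kappa(x,y)\,dx\,dy.$$

Let $\kappa_\varepsilon$ be $\kappa$ mollified in both variables. The kernel $\kappa$ is symmetric and bounded by $C/|x-y|$. By (1), $\kappa_\varepsilon$ is symmetric and bounded by $C/\max(|x-y|,\varepsilon)$. It converges to $\kappa$ off the diagonal. Moving the mollifiers onto $\kappa$ and using $\omega=h(cJ-W)$ gives
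$$\begin{aligned}
-\int\nabla\psi\cdot(A_\varepsilon\times\alpha_\varepsilon)
={}&h\iint_{K\times K}c(z')\big(T(z)\times T(z')\big)\cdot\kappa_\varepsilon(z,z')\,dz\,dz'\\
&-h\int_{\mathbb R^3}\!\int_K\big(T(z)\times W(y)\big)\cdot\kappa_\varepsilon(z,y)\,dz\,dy .
\end{aligned}\tag{8}$$
We let $\varepsilon\to0$ in each of the three terms.

*The left side.* Write $A_\varepsilon\times\alpha_\varepsilon=A_\varepsilon\times(\alpha_\varepsilon-h\varphi A_\varepsilon)$. By the Hölder bound on $\varphi$ and (2),
$$|\alpha_\varepsilon-h\varphi A_\varepsilon|\le|(\alpha_0+\nabla\varphi)_\varepsilon|+C\varepsilon^{1/2}P_\varepsilon\le CQ.$$
So $|A_\varepsilon\times\alpha_\varepsilon|\le CPQ$, and dominated convergence gives the limit $-\int\nabla\psi\cdot W$. Since $\operatorname{div}(cJ-W)=0$, this equals $-\int_Kc\,d\psi$.

*The first term on the right.* The factor $(T(z)\times T(z'))\cdot\kappa_\varepsilon(z,z')$ is bounded and antisymmetric in $z,z'$. We may therefore replace $c(z')$ by $\frac12(c(z')-c(z))$. The new integrand is dominated by $C|z-z'|^{-1/2}$. Hence the limit is minus the first term on the right of (7).

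*The second term on the right.* The integrand is dominated by $CP(y)Q(y)/|z-y|$, which is integrable by Lemma 3(d). For $y\in X$,
$$\int_K\big(T(z)\times W(y)\big)\cdot\kappa(z,y)\,dz=W(y)\cdot\big(A^\psi(y)-\psi(y)A(y)\big)=W(y)\cdot A^\psi(y),$$
because $W\cdot A=0$. Hence the limit is $-h\int W\cdot A^\psi$.

Changing all signs gives (7). ∎

**Proposition 9.** *For every real function $\psi$ on $K$ that is Lipschitz in arclength,*
$$\Big|\int_Kc\,d\psi\Big|\le\frac{|h|H}5\,E(\psi).$$

*Proof.* First let $\psi\in C_c^\infty(\mathbb R^3)$. The first term on the right of (7) has modulus at most $|h|\frac H{4\pi}E(\psi)$.

For the second term, only the component of $A^\psi$ perpendicular to $A$ matters, since $W\cdot A=0$. As $|W|\le N|A|Q$, it follows that
$$|W\cdot A^\psi|\le NQ\,|A^\psi\times A|.$$
For $y\in X$, put $b_z(y)=T(z)\times k(y-z)$. Antisymmetry of the cross product gives a second cancellation:
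$$A^\psi\times A=\frac12\iint_{K\times K}\big(\psi(z)-\psi(z')\big)\,b_z\times b_{z'}\,dz\,dz'.$$
By Lemma 3(b), therefore, $\int|W\cdot A^\psi|\le7\Theta N\,E(\psi)$. Lemma 7 now gives
$$\Big|\int_Kc\,d\psi\Big|\le\frac{1+\sqrt2}{4\pi}\,|h|H\,E(\psi)\le\frac{|h|H}5E(\psi).$$

Now let $\psi$ be Lipschitz in arclength. Since $\delta<\infty$, it is Lipschitz for the Euclidean metric, so it extends to a compactly supported Lipschitz function on $\mathbb R^3$. Its mollifications converge uniformly and have bounded Lipschitz constants. Their derivatives along $K$ therefore converge weak-$*$ in $L^\infty(K)$, which gives $\int_Kc\,d\psi_\varepsilon\to\int_Kc\,d\psi$. Also $E(\psi_\varepsilon)\to E(\psi)$ by dominated convergence, with majorant $C|z-z'|^{-1/2}$. The inequality passes to the limit. ∎

## 5. Proof of Theorem 1

Suppose that $\Delta_K(e^h)=0$ and $|h|\Theta\delta\le1/3$. The knot is nontrivial, so $\delta\ge5\pi/3>5$ by [DS]. Thus $7|h|\Theta\le7/15$, and (5) holds.

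Let $x\ne y$ be points of $K$, and put $\ell=d_K(x,y)$. Parametrise $K$ by arclength as $\gamma$. After exchanging $x$ and $y$ if necessary, we may assume that $\gamma(0)=x$ and $\gamma(\ell)=y$. Consider the moving arc $a_s=\gamma([s,s+\ell])$, and for small $\eta>0$ set
$$\psi=\frac1\eta\int_0^\eta\mathbf 1_{a_s}\,ds.$$
This function is Lipschitz in arclength. Since $E$ is a seminorm, Lemma 4 gives
$$E(\psi)\le9\Theta\sqrt{\delta\ell}\le9\Theta\delta\,|x-y|^{1/2}.$$
As $\eta\to0$,
$$\int_Kc\,d\psi=\frac1\eta\int_0^\eta\big(c(\gamma(s))-c(\gamma(s+\ell))\big)\,ds\longrightarrow c(x)-c(y).$$
Proposition 9 therefore yields
$$|c(x)-c(y)|\le\tfrac95|h|\Theta\delta\,H\,|x-y|^{1/2}\le\tfrac35H\,|x-y|^{1/2}.$$

This holds for all $x,y$, so $H\le\frac35H$. As $H$ is finite, $H=0$, and $c$ is a constant $c_0$. Lemma 7 gives $N=0$, so $W=0$. By (6), $\alpha=hc_0A$. With $u=c_0-\varphi$, this says that
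$$\alpha_0=\nabla u+huA$$
weakly on $X$. The function $u$ is continuous, and $\alpha_0$ and $A$ are smooth on $X$. The equation then shows inductively that $u$ is smooth on $X$. This contradicts Lemma 5.

Hence $|h|\Theta\delta>1/3$. The second inequality follows from $\Theta\le4\delta$. ∎

## 6. Consequences

The standard facts about the Alexander polynomial used below can be found in [BZ]. The symbol $\doteq$ means equality up to a unit.

**Proof of Theorem 2.** The number $\zeta=e^{2\pi i/pq}$ is a simple root of
$$\Delta_{T_{p,q}}(t)\doteq\frac{(t^{pq}-1)(t-1)}{(t^p-1)(t^q-1)}.$$
By Theorem 1, every knot whose Alexander polynomial vanishes at $\zeta$ satisfies
$$\delta\ge\sqrt{\frac{pq}{24\pi}}\ge\frac{\sqrt{pq}}9.$$
This covers $T_{p,q}$. It also covers $T_{p,q}\#\mathcal J$, since $\Delta$ is multiplicative under connected sum.

If $\mathcal K$ is concordant to $T_{p,q}$, then $\Delta_{\mathcal K}(t)\Delta_{T_{p,q}}(t)\doteq f(t)f(t^{-1})$ for some $f\in\mathbb Z[t]$, by Fox and Milnor [FM]. Every root of this product on the unit circle has even multiplicity. Hence $\Delta_{\mathcal K}(\zeta)=0$. ∎

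**Corollary 10 (twist families).** *Let $U$ be an unknot disjoint from a knot $K$, with linking number $w\ge2$. Let $\mathcal K_n$ be obtained from $K$ by $n$ full twists along $U$. Then $\delta(\mathcal K_n)\ge w\sqrt{|n|}/9$ for all sufficiently large $|n|$.*

*Proof.* Let $D(t,s)$ be the Alexander polynomial of $K\cup U$. Twisting is a homeomorphism of link exteriors, so the Torres formula [To] gives
$$D(t,t^{\pm nw})\doteq\frac{t^w-1}{t-1}\,\Delta_{\mathcal K_n}(t),\qquad D(1,s)\doteq\frac{s^w-1}{s-1},$$
where the sign depends only on conventions.

As $|n|\to\infty$, the entire functions $u\mapsto D(e^{u/n},e^{\pm wu})$ converge locally uniformly to $D(1,e^{\pm wu})$. This limit is not identically zero and vanishes at $2\pi i/w^2$. By Hurwitz's theorem, the functions have zeros $u_n\to2\pi i/w^2$. The factor $(t^w-1)/(t-1)$ is nonzero near $t=1$, so $\Delta_{\mathcal K_n}(e^{u_n/n})=0$ for large $|n|$. Apply Theorem 1 and use $24\pi<81$. ∎

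**Corollary 11 (iterated torus knots).** *For each $M$, only finitely many iterated torus knots have distortion at most $M$. In particular, this holds for the knots of irreducible plane curve singularities.*

*Proof.* Start from a nontrivial torus knot $T_{p_1,q_1}$ and take successive $(p_i,q_i)$-cables for $2\le i\le n$, with all $p_i\ge2$. The Alexander polynomial is
$$\prod_{i=1}^n\Delta_{T_{p_i,q_i}}(t^{w_i}),\qquad w_i=p_{i+1}\cdots p_n.$$
Whenever $|q_i|\ge2$, Theorem 1 gives $p_i|q_i|w_i\le81M^2$. The case $i=1$ bounds $n$, $q_1$ and every $p_i$. The other cases bound the remaining $q_i$. ∎

**Corollary 12 (determinant and genus).** *A knot type of genus $g$ and distortion $\delta$ satisfies*
$$|\Delta(-1)|\le(1+64\pi^2\delta^4)^g.$$
*Consequently, the twist knot with $n\ge1$ half-twists has distortion at least $n^{1/4}/5$. Also, only finitely many alternating knots have both genus and distortion below a given bound.*

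*Proof.* Write $\Delta(t)=\nabla(t^{1/2}-t^{-1/2})$. The Conway polynomial factors as $\nabla(z)=\prod_{j=1}^d(1-z^2/z_j^2)$, with $d\le g$.

If $|z_j|\le1$, put $h=2\operatorname{arsinh}(z_j/2)$. Then $\Delta(e^h)=0$, and comparison of power series gives
$$|h|\le2\arcsin(|z_j|/2)\le\tfrac\pi3|z_j|.$$
Theorem 1 gives $|z_j|\ge1/(4\pi\delta^2)$. This bound is trivially true when $|z_j|>1$. Evaluating $\nabla$ at $z=2i$ proves the inequality.

The twist knot has genus $1$ and determinant $2n+1$, so $\delta^4\ge n/(32\pi^2)\ge n/625$. Finally, the crossing number of an alternating knot is at most its determinant, by Bankwitz's theorem. ∎

**What remains open.** For large odd $q$, Theorem 2 and [St] give
$$\frac{\sqrt{2q}}9\le\delta(T_{2,q})\le\frac{7q}{\log q}.$$
We do not determine the exact growth rate. The knots $T_{p,p+1}$ show that a better lower exponent must use more information than the distance from $1$ to the nearest Alexander root.
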